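# The surface term in the Donsker–Varadhan asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the second-order term of the annealed survival probability among hard random traps in every dimension $d\ge2$, both for Brownian motion among Poisson traps and for random walk among Bernoulli traps. It is the area of the optimal sphere times a surface tension given by a cell formula. The same constant gives the second term of the Lifshitz tail and of the ground-state energy in a large box.

## 1. Introduction

Let $Z(t)$ be the probability, averaged over the traps, that a diffusing particle survives until time $t$. Donsker and Varadhan [DV] proved that $\log Z(t)\sim-c\,t^{d/(d+2)}$. The optimal strategy uses a trap-free ball of radius $R\asymp t^{1/(d+2)}$. The prediction that the next term is a constant times $t^{(d-1)/(d+2)}\asymp R^{d-1}$ goes back to a non-rigorous calculation of Lubensky [L].

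The best rigorous results that I know of are the following.

* Bolthausen [B, Proposition 2.1] proved the lower bound $\log Z(t)\ge-c\,t^{d/(d+2)}-CR^{d-1}$.
* Sznitman's enlargement of obstacles [S, Chapter 4] and the coarse graining of Berestycki and Cerf [BC] give upper bounds with an error $R^{d-\gamma}$, for some $\gamma\in(0,1)$.
* Ding, Fukushima, Sun and Xu [DFSX1] proved that the boundary of the range of the surviving walk has size at most $R^{d-1}(\log R)^C$. In [DFSX2, §2] they note that little is known about the error term in $\log Z$.

We prove the predicted expansion.

**Theorem 1.** *Let $d\ge2$. Let $Z(t)$ be one of the following.*

* *$E\exp(-\nu|\mathcal W_t|)$, where $\nu>0$ and $\mathcal W_t$ is the Wiener sausage of a compact convex set with nonempty interior.*
* *$E\,p^{\#\mathcal R_t}$, where $0<p<1$ and $\mathcal R_t$ is the range of simple random walk on $\mathbb Z^d$, in discrete or continuous time.*

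*Let $c$ be the Donsker–Varadhan constant. There is $a_1\in\mathbb R$ such that*
$$\log Z(t)=-c\,t^{\frac d{d+2}}-a_1t^{\frac{d-1}{d+2}}+o\big(t^{\frac{d-1}{d+2}}\big).$$
*For the walk, $a_1<0$ for every $p$. For the sausage of a ball, $a_1$ is negative below a critical radius and positive above it.*

The starting point is the idea of Biskup and Procaccia [BP]: replace a random shape by a skeleton of low entropy, and balance the principal eigenvalue against a perimeter. Their model has the perimeter built into its Hamiltonian. Here the perimeter is extracted from the eigenvalue itself. We cut the ground state at a small height, apply the Faber–Krahn inequality above the cut, and treat the part below it as an interface.

As in [BP], piecewise affine interpolation links the lattice to the continuum. The use of cells follows the Wulff construction [Bo, C]. The identity $|\nabla u|^2+1=|\nabla u-n|^2+2\partial_nu$, for a unit vector $n$, is the usual calibration for the Alt–Caffarelli functional [AC].

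## 2. Setting and main theorem

### 2.1 The two models

After rescaling space and time, both models can be built from a Poisson process $\omega$ of unit intensity on $\mathbb R^d$. A set is *vacant* if it contains no point of $\omega$, and *occupied* otherwise. Each $x\in\omega$ creates a trap $K(x)$.

**(P)** Here $K(x)=x+K$, where $K$ is compact and convex with nonempty interior. Put $\mathcal V=H^1_{\rm loc}(\mathbb R^d)$, let $I$ be the identity, and let $\int^*=\int$.

**(B)** Here $K(x)$ is the site $\delta\lfloor x/\delta\rfloor$ of $\delta\mathbb Z^d$, where $p=e^{-\delta^d}$. Cut each lattice cube into $d!$ simplices according to the order of the coordinates. Let $If$ be the piecewise affine interpolation of the values of $f$ at the sites, and let $\mathcal V$ be the range of $I$. Put $\int^*f=\delta^d\sum_xf(x)$ and $\Delta f(x)=\delta^{-2}\sum_{y\sim x}(f(y)-f(x))$. On a simplex, each partial derivative of $If$ is a difference quotient along a lattice edge.

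Fix $r_0\ge1$ that bounds the diameter of the simplices and satisfies $K(x)\subset B_{r_0}(x)$. Write $\mathcal D(f)=\int|\nabla f|^2$. In both models, for compactly supported $f\in\mathcal V$, $\mathcal D(f)$ is the quadratic form of $-\Delta$ and
$$\int f^2\le\int^*f^2\le\int f^2+C\mathcal D(f).\tag{2.1}$$

For an open axis-parallel cube $\Lambda$, let $\lambda(\Lambda)$ be the lowest eigenvalue of $-\Delta$ with Dirichlet conditions on the traps and outside $\Lambda$. From now on, $Z(t)$ is the annealed survival probability for the generator $\Delta$. For a cube $Q$, we write $aQ$ for its concentric dilate.

Let $j^2$ be the principal eigenvalue of the unit ball, and put
$$\lambda_R=j^2/R^2,\qquad V=V_R=|B_R|,\qquad P=P_R=|\partial B_R|.$$
Let $u_R\ge0$ be the continuum ground state of $B_R$, normalised by $|\nabla u_R|=1$ on $\partial B_R$. Put $T=T_R=\int u_R^2\asymp R^{d+2}$. The divergence theorem and Rellich's identity give
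$$\lambda_R\int u_R=P,\qquad 2\lambda_RT=RP.\tag{2.2}$$
In particular, $\rho\mapsto V_\rho+T_R\lambda_\rho$ is minimal at $\rho=R$.

### 2.2 The surface tension

A *cell* is a cube $Q$ of side $L$, in any position and orientation, together with a unit normal $n_Q$ to one of its faces. Its height function is $z(x)=(x-\text{centre})\cdot n_Q$.

Let $\mathcal V(Q)$ be the set of $v\in\mathcal V$ that equal $Iz_+$ at all points within distance $2r_0$ of $Q^c$. Define
$$\mathcal E(Q)=\inf\Big\{\int_Q|\nabla v|^2:\ v\in\mathcal V(Q),\ v=0\text{ on }K(x)\text{ for all }x\in\omega\cap Q\Big\},$$
$$\Xi(Q)=\mathbb E\,e^{L^d-\mathcal E(Q)},\qquad \kappa_L(n)=\sup\big\{L^{1-d}\log\Xi(Q):\ Q\text{ has side }L,\ |n_Q-n|<1/L\big\}.$$

The function $\kappa_L$ is lower semicontinuous on the unit sphere. Let $\bar\kappa_L$ be its average, and set
$$\sigma=-\limsup_{L\to\infty}\bar\kappa_L .$$
Take $v=Iz_+$ and require $Q\cap\{z>-2r_0\}$ to be vacant. This gives the first of the following bounds, for large $L$, and the second is trivial:
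$$-C_*\le L^{1-d}\log\Xi(Q)\le L.\tag{2.3}$$

**Theorem 2.** *The constant $\sigma$ is finite. For each $\beta\ge2$, uniformly over cubes $\Lambda$ with side between $3R$ and $R^\beta$,*
$$\log\mathbb P\big(\lambda(\Lambda)\le\lambda_R\big)=-V_R-\sigma P_R+o(P_R)\qquad(R\to\infty).$$

**Corollary 3.**

1. *If $T_R=t$, that is $R^{d+2}=2j^2t/(d|B_1|)$, then $\log Z(t)=-(1+\frac d2)V_R-\sigma P_R+o(P_R)$.*
2. *The integrated density of states satisfies $\log\mathcal N(\lambda_R)=-V_R-\sigma P_R+o(P_R)$.*
3. *If $V_R=d\log\ell$, then almost surely, as $\ell\to\infty$,*
$$\lambda\big((-\ell,\ell)^d\big)=j^2R^{-2}+2\sigma j^2R^{-3}+o(R^{-3}).$$

**Proposition 4.** *In model (B), $\sigma\le-\delta/(6\sqrt d)$. In model (P) with $K$ a ball of radius $a$, the function $\sigma(a)-a$ is nondecreasing, and $\sigma(a)\to-\infty$ as $a\to0$.*

Theorem 1 follows from Corollary 3(1) and Proposition 4 by scaling. Discrete time is treated in §6.

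Besides textbook estimates, we use two published inequalities for the continuum Dirichlet eigenvalue $\lambda^{\rm c}(O)$ of a bounded open set $O$.

* **Quantitative Faber–Krahn** [BDV]. If $|O|=V_\rho$, then $\lambda^{\rm c}(O)/\lambda_\rho-1\ge c\inf_y\big(|O\triangle B_\rho(y)|/V_\rho\big)^2$.
* **Brunn–Minkowski** [BL]. $\lambda^{\rm c}(O+O')^{-1/2}\ge\lambda^{\rm c}(O)^{-1/2}+\lambda^{\rm c}(O')^{-1/2}$. This is needed only for Proposition 4.

Constants $c,C$ depend only on the model and on $\beta$, unless stated otherwise. The radius $R$ is always large compared with all fixed parameters.

## 3. Skeletons

### 3.1 A priori bounds

Partition space into boxes of side $\log R$, and let $G$ be the union of the vacant ones that meet $2\Lambda$. Since $d\ge2$, a union bound gives
$$\mathbb P(|G|>2V)\le\big(R^Ce^{-(\log R)^d}\big)^{2V/(\log R)^d}\le e^{-3V/2}.$$
For upper bounds it therefore suffices to consider the event
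$$\mathcal G=\{\lambda(\Lambda)\le\lambda_R,\ |G|\le2V\}.$$

On $\mathcal G$, let $u\ge0$ be a principal eigenfunction with eigenvalue $\lambda$, extended by zero and normalised by $\int u^2=T$. It is continuous. Put $E_s=\{u>s\}$. By (2.1) and the inequality $u\le e^{\lambda R^2}e^{R^2\Delta}u$,
$$\mathcal D(u)\le\lambda_RT+CR^{d-2},\qquad \sup u\le CR.\tag{3.1}$$

A *spot* means a ball of a fixed radius small enough to fit in $K$ in model (P), and a site in model (B). If a box $Q$ of side $\log R$ is occupied, then $u$ vanishes on a spot in $3Q$. Poincaré's inequality gives $\int_{3Q}u^2\le C(\log R)^{d+2}\int_{3Q}|\nabla u|^2$. Hence
$$\int_{G^c}u^2+\int_{G^c}^*u^2\le R^{d+o(1)}.\tag{3.2}$$

It follows that $\int(u-s)_+^2\ge T-CsR^{d+1}$ for $s\ge1$. Thus $\lambda^{\rm c}(E_s)\le\lambda_R(1+Cs/R)$ for $1\le s\le cR$, and the Faber–Krahn inequality gives
$$|E_s|\ge V-CsP\qquad(s\ge1).\tag{3.3}$$

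**Lemma 5.** *Fix $k>0$, and put $f=I(u-k)_+$ and $\mu=|\Delta f|$, viewed as a measure. Then $\mu(\mathbb R^d)\le CP$. Suppose an axis-parallel cube $Q$ of side $r\ge C$ contains a spot on which $f\le b$. Then*
$$\sup_Qf\le C\big(b+r^2/R+\mu(3Q)\log r\big).$$
*The constants do not depend on $k$.*

*Proof.* Kato's inequality gives $-\Delta f\le\lambda u1_{E_k}\le C/R$. Since $\Delta f$ has total integral zero, (3.1) and (3.2) give
$$\mu(\mathbb R^d)\le2\lambda\int_{E_k}^*u\le 2\lambda\big(CR^{d+1}+k^{-1}R^{d+o(1)}\big)\le CP.$$

Let $f_0\ge0$ be the harmonic function in $3Q$ with the boundary values of $f$. The maximum principle gives $f\le f_0+Cr^2/R$. By Harnack's inequality, $\sup_Qf_0$ is at most $C$ times the average of $f_0$ over the spot. The Green function of $3Q$, averaged over a spot in one variable, is at most $C\log r$. So that average of $f_0$ is at most $b+C\mu(3Q)\log r$. ∎

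### 3.2 A vacant set of low entropy

**Proposition 6.** *There is $m_0$ with the following property. Fix $m\ge m_0$ and $0<k\le m$. For large $R$, on $\mathcal G$ there is a vacant set $F=F_{k,m}$ such that:*

* *(a) $|E_s\setminus F|\le Cm^d(\log m)P/s$ for all $s\ge4k$.*
* *(b) For each $q\ge0$, the number of sets of volume at most $V+q$ that occur as $F$ is at most $\exp\big(Cm^{-d}q+Ck^{-1}P\log m\big)$.*

*The constants do not depend on $k$ or $m$.*

*Proof.* In this proof, boxes are those of the grid $m\mathbb Z^d$. Let $\Omega$ be the union of the components of $E_{2k}$ that meet $E_{4k}$. Let $A$ be the union of the boxes that meet $\Omega$, and let $F$ be the union of the vacant boxes of $A$.

*Occupied boxes.* Suppose an occupied box $Q$ meets $E_s$, where $s\ge2k$. Lemma 5, applied to $3Q$ with $b=0$, gives $\mu(9Q)\ge cs/\log m$. So there are at most $CP(\log m)/s$ such boxes. This proves (a), because $E_{4k}\subset A$. It also shows that $A$ has at most $CP(\log m)/k$ occupied boxes.

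*Components.* For a component $\Omega'$ of $\Omega$, put $w=I[(u-2k)1_{\Omega'}]$. Then $-\Delta w\le\lambda\sup_{\Omega'}u\le2\lambda_R\sup w$. Duhamel's formula at time $1/(4\lambda_R)$ gives
$$\sup w\le CR^{-d}\int^*w+\tfrac12\sup w .$$
Hence $\int^*1_{\Omega'}\ge cR^d$. By (3.2), $\Omega$ has at most $R^{o(1)}$ components.

*Encoding.* Consider dyadic cubes of side $2^im$ with $i\ge0$. Let $\mathcal T$ consist of the maximal such cubes with $3Q\subset F$, together with the boxes of $A$ that these do not cover. Then $\mathcal T$ partitions $A$.

Touching members of $\mathcal T$ have sides within a factor of two. Indeed, a dyadic cube $Q'$ that touches $Q$ and has half its side satisfies $3Q'\subset3Q$.

So $\mathcal T$ is a union of at most $R^{o(1)}$ connected sets in a fixed graph of bounded degree. In such a graph, at most $C^N$ connected sets of size $N$ contain a given root. All members of $\mathcal T$ have side at most $CR$, because $|G|\le2V$, so each root has at most $R^C$ possible values. Marking the occupied boxes recovers $F$ from $\mathcal T$. Therefore at most $\exp(CN+R^{o(1)})$ sets $F$ arise with $\#\mathcal T\le N$.

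*Size of $\mathcal T$.* Let $Q\in\mathcal T$ be vacant, with side $r$. By maximality, $7Q$ contains a box that is not in $F$. Either that box is occupied, or $u\le4k$ on it. In both cases $9Q$ contains a spot on which $f\le4r$. By Lemma 5, for a constant $C_1\ge4$,
$$\text{either}\quad\mu(27Q)>r/\log r\quad\text{or}\quad Q\subset F\setminus E_{C_1r}.$$

At most $CP(\log r)/r$ cubes of side $r$ satisfy the first alternative. If $|F|\le V+q$, then (3.3) and (a) give
$$|F\setminus E_{C_1r}|=|F|-|E_{C_1r}|+|E_{C_1r}\setminus F|\le q+CrP+Cm^d(\log m)P/r.$$
So at most $qr^{-d}+CP(\log r)/r$ cubes satisfy the second alternative.

Summing over $r=2^im$ and adding the occupied boxes gives $\#\mathcal T\le2m^{-d}q+CP(\log m)/k$. This proves (b). ∎

A given set $F$ is vacant with probability $e^{-|F|}$. Taking $m_0$ large and summing over integer $q$, we get, for $M\ge0$,
$$\mathbb P\big(\mathcal G,\ |F_{k,m}|>V+MP\big)\le\exp\big(-V-\tfrac12MP+Ck^{-1}P\log m\big).\tag{3.4}$$
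By (3.3) and (a), $|F_{1,m_0}|\ge V-CP$. So (b) and (3.4) already give a bound of surface order:
$$\mathbb P\big(\lambda(\Lambda)\le\lambda_R\big)\le e^{-V+CP}.\tag{3.5}$$

## 4. The sharp upper bound

### 4.1 Frames

Put
$$S=R^{1/10},\qquad D=R^{3/4},\qquad J=\lfloor\sqrt{\log R}\rfloor,\qquad\theta=J^{-1/16}.$$

Fix a maximal $R^{-1/4}$-separated set of unit vectors. For $y\in\mathbb Z^d$, consider the polytope circumscribed about $B_{R-D}(y)$ with these outer normals. Its faces have inradius at least $cD$, diameter at most $CD$, and total area $P(1+O(R^{-1/4}))$.

Erect an outward right prism of height $2D$ on each face. By convexity the prisms have disjoint interiors. In each prism, $n$ is the inward normal, $\zeta$ is the distance to the face, and a *fibre* is a segment parallel to $n$. Sets of fibres are measured by their base area.

Given $L=R^{o(1)}$, pack each face in a fixed way with $(d-1)$-dimensional cubes $\Sigma_i$ of side $L$, leaving a fraction $O(L/D)$ uncovered. The part of the prism over $\Sigma_i$ is a *column*.

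A *frame* consists of:

* a point $y\in\mathbb Z^d\cap2\Lambda$;
* a scale $L\in\{(\log R)^{3l}:1\le l\le J\}$;
* an integer $h\in[h_0,2h_0]$, where $h_0=\sqrt L\,J^{-1/8}$;
* in each column, a cell $Q_i$ with cross-section $\Sigma_i$ and normal $n$, centred at an integer value of $\zeta$.

There are at most $CP/(\log R)^3$ columns, so the number of frames is $e^{o(P)}$.

For $x\in\Sigma_i$, the direction of $y-x$ is within $CR^{-1/4}<1/L$ of $n$. Hence $\log\Xi(Q_i)\le\int_{\Sigma_i}\kappa_L\big(\frac{y-x}{|y-x|}\big)\,dx$. Project radially onto the sphere and use (2.3). Uniformly over frames,
$$\sum_i\log\Xi(Q_i)\le\big(\bar\kappa_L+O(LR^{-1/4})\big)P\le(-\sigma+o(1))P.\tag{4.1}$$

Write $\operatorname{med}$ for the median of three numbers. For a cell $Q_i$ with height function $z$, put
$$g(x)=h\operatorname{med}\Big(0,\ \frac{\operatorname{dist}(x,Q_i^c)}{\theta L}-1,\ 1\Big).$$
Then $|\nabla g|\le\gamma:=h/(\theta L)$, and
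$$\gamma^2\sum_i|Q_i|\le CJ^{-1/8}P=o(P).\tag{4.2}$$

For a constant $r\ge10r_0$, define
$$U_i=Q_i\cap\{z>g-r\},\qquad W_i=Q_i\cap\{-g-r\le z\le g-r\},\qquad W=\bigcup_iW_i,$$
$$Y_i=|U_i|-L^d+\inf_v\int_{Q_i}|\nabla v|^2 .$$
The infimum is over $v\in\mathcal V(Q_i)$ that vanish on $K(x)$ for all $x\in\omega\cap W_i$, and also for every $x\in Q_i\setminus(U_i\cup W_i)$.

Thus $Y_i$ depends only on $\omega\cap W_i$. When $U_i$ is vacant, every such $v$ is admissible for $\mathcal E(Q_i)$. By independence,
$$\mathbb Ee^{-Y_i}\le\Xi(Q_i).\tag{4.3}$$

### 4.2 The deterministic estimate

**Proposition 7.** *Let $\varepsilon>0$ and $H,M\ge1$. There are $r\ge10r_0$ and $k\in(0,\frac12)$ such that the following holds for every fixed $M'$ and all large $R$. If $\mathcal G$ occurs, $|E_H|\le V+MP$ and $|E_k|\le V+M'P$, then some frame satisfies*
$$\sum_iY_i\le|E_H\setminus W|-V+\varepsilon P.$$

*Proof.* We choose $r\ge\max(2H,10r_0)$ and $k$ at the end. Constants in Steps 1–3 may depend on $M'$.

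**Step 1: above the level $S$.** Let $w=(u-S)_+$ and write $|E_S|=V_\rho$. By (3.3) and the hypothesis, $\rho=R+O(S)$.

The symmetric decreasing rearrangement $w^*$ lies in $H_0^1(B_\rho)$ and has Rayleigh quotient at most $\lambda_\rho(1+CS/R)$. By the spectral gap of the ball, its component orthogonal to $u_\rho$ has squared norm at most $CTS/R$. Since $\int w^2\le T$,
$$\int w=\int w^*\le\big(1+C\sqrt{S/R}\big)\int u_R .$$
By (3.2) and (2.2),
$$\int w^2\ge T-2S\int w-R^{d+1/2}\ge T-\lambda_R^{-1}\big(2SP+o(P)\big).$$
The Faber–Krahn inequality and the minimising property of $R$ now give
$$\mathcal D(w)+|E_S|\ge\lambda_\rho T+V_\rho-2SP-o(P)\ge\lambda_RT+V-2SP-o(P).$$

For $k\le s<s'\le S$, define the additive quantity
$$X(s,s')=\int_{s<u\le s'}\big(|\nabla u|^2+1\big)-2(s'-s)P.$$
The previous inequality and (3.1) yield
$$\int_{u\le s}|\nabla u|^2+X(s,S)\le|E_s|-V+2sP+o(P).\tag{4.4}$$
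In particular, $X(k,S)\le CP$.

**Step 2: choice of $y$ and $L$.** We have $\lambda^{\rm c}(E_k)\le\lambda_R(1+C/R)$ and $|E_k|=V+O(P)$. By [BDV] and (3.3), there is $y\in\mathbb Z^d\cap2\Lambda$ with
$$|E_k\triangle B_R(y)|+|E_S\triangle B_R(y)|\le CR^{d-1/2}.$$

The part $\zeta\le D/2$ of each prism lies inside $B_R(y)$, and the part $\zeta\ge D$ lies outside. By Fubini's theorem and Markov's inequality, there are $\zeta_1\in[0,D/2]$ and $\zeta_2\in[3D/2,2D]$ such that all fibres outside a set of measure $CR^{-1/4}P$ satisfy
$$u(\zeta_1)>S,\qquad u(\zeta_2)\le k,\qquad|\{\zeta\ge D:u>k\}|\le D/4 .$$
Call these fibres *regular*. From now on, truncate all fibres and columns to $\zeta_1\le\zeta\le\zeta_2$. Let $\Pi$ be the union of the truncated prisms.

Use $|\nabla u|^2+1=|\nabla u-n|^2+2\partial_nu$, and integrate $\partial_n\operatorname{med}(s,u,s')$ along the fibres. The integral equals $s'-s$ on regular fibres and is at least $-S$ on the others. Hence
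$$\int_{\Pi\cap\{s<u\le s'\}}|\nabla u-n|^2\le X(s,s')+CSR^{-1/4}P.\tag{4.5}$$

The $J$ intervals $(L/\log R,4L]$ that correspond to the allowed values of $L$ are disjoint subsets of $(k,S]$. Apply (4.5) with $(s,s')=(k,S)$. For one of these values of $L$,
$$\int_{\Pi\cap\{L/\log R<u\le4L\}}|\nabla u-n|^2\le CP/J.\tag{4.6}$$

**Step 3: the interface is flat to within $o(\sqrt L)$.** Let $z$ be the coordinate in direction $n$. Its origin in each column is fixed below. On a fibre, put
$$\xi=\int_{k<u\le S}(\partial_zu-1)^2dz,\qquad\xi'=\int_{L/\log R<u\le4L}(\partial_zu-1)^2dz.$$
A regular fibre is *good* if $\xi\le\sqrt J$ and $\xi'\le1/\sqrt J$. By (4.5) and (4.6), the fibres that are not good have measure $o(P)$.

On a good fibre, let $z_1$ be the first point where $u=S$, and let $z_0$ be the last point before $z_1$ where $u=k$. Since $(a-1)^2\ge4a_-$, the total downward variation of $\operatorname{med}(k,u,S)$ is at most $\xi$. So $u\le k+\xi$ before $z_0$, and $u\ge S-\xi$ after $z_1$. Since $(a-1)^2\ge1-2a$, we also have
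$$|\{z<z_0:u>k\}|\le\xi\le\sqrt J.\tag{4.7}$$

On $[z_0,z_1]$, the Cauchy–Schwarz inequality gives $|u-(z-z_0)|\le1+\sqrt{\xi(z-z_0)}$. Therefore $z_1>z_0+3L$, and $u>2L$ beyond $z_0+3L$. Also $L/\log R<u\le4L$ when $2L/\log R\le z-z_0\le3L$. Using $\xi'$ on this last interval, we obtain
$$|u-(z-z_0)|\le1+\sqrt{2\xi L/\log R}+\sqrt{3\xi'L}\le C\sqrt L\,J^{-1/4}\quad\text{on }[z_0,z_0+3L].\tag{4.8}$$

To compare different fibres, let $z_{\rm out}$ be the coordinate of the outer end of the column. For the fibre over $x'\in\Sigma_i$, put
$$b(x')=z_{\rm out}+\int\operatorname{med}(0,\,2-u/L,\,1)\,dz.$$
On good fibres, $b=z_0+\frac32L+O(\sqrt LJ^{-1/4})$. Let $b_i$ be the mean of $b$ over $\Sigma_i$, and let $\nabla'$ be the gradient orthogonal to $n$. By (3.3), $|\{L<u\le2L\}|\le CLP$. The Poincaré and Cauchy–Schwarz inequalities and (4.6) give
$$\sum_i\int_{\Sigma_i}|b-b_i|\le CL\sum_i\int_{\Sigma_i}|\nabla'b|\le C\int_{\Pi\cap\{L<u\le2L\}}|\nabla'u|\le CP\sqrt{L/J}.$$

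Call a good fibre *flat* if $|b-b_i|\le\sqrt LJ^{-1/4}$. The fibres that are not flat have measure $o(P)$.

In each column that has a flat fibre, centre $Q_i$ at a height within distance $1$ of $b_i-\frac32L$. This cell lies in the truncated column, because regularity forces $z_0\ge z_{\rm out}+D/4$ and because $z_1>z_0+3L$. In any other column, place $Q_i$ anywhere in the truncated column. Now let $z$ be the height function of $Q_i$. On flat fibres, $|z_0|\le C\sqrt LJ^{-1/4}=o(h_0)$.

Define the strips
$$\Gamma_i^-=Q_i\cap\{|z+g|\le2r\},\qquad\Gamma_i^+=Q_i\cap\{|z-g|\le2r\}.$$
They lie in $\{|z|\le L/4\}$, where $g$ does not depend on $z$. So each fibre meets each strip in length $4r$. The fibres that are not flat, or on which $g<h$ in this range, have measure $o(P)$.

On the remaining fibres, (4.8) gives $u>r$ in $\Gamma_i^+$. The strip $\Gamma_i^-$ lies before $z_0$. By (4.7), the length of $\Gamma_i^-\cap E_k$ on such a fibre, averaged over the allowed integers $h$, is at most $Cr\sqrt J/h_0=o(1)$. We can therefore choose $h$ so that
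$$\sum_i\Big(|\Gamma_i^-\cap E_k|+|\Gamma_i^+\setminus E_r|+|(\Gamma_i^-\cup\Gamma_i^+)\cap\{g<h\}|\Big)=o(P).\tag{4.9}$$
This completes the frame.

**Step 4: clamping.** Put
$$v_i=I\operatorname{med}\big((z-g)_+,\ u,\ (z+g)_+\big)\in\mathcal V(Q_i).$$
If $x\in\omega\cap W_i$, then $z-g<0$ and $u=0$ on $K(x)$. If $x\in Q_i\setminus(U_i\cup W_i)$, then $z+g<0$ on $K(x)$. So $v_i$ is admissible for $Y_i$.

Write $e(f)=|\nabla f-n1_{\{f>H\}}|^2$ and $\mathcal X=\sum_i\int_{Q_i\setminus E_S}e(u)$. By (4.4) and (4.5) with $s=H$,
$$\mathcal X\le|E_H|-V+2HP+o(P)\le(M+2H+1)P.\tag{4.10}$$
We claim that
$$\sum_i\int_{Q_i}e(v_i)\le\mathcal X+\eta,\qquad\sum_i\big|\big(U_i\cup(W_i\cap E_H)\big)\setminus\{v_i>H\}\big|\le\eta,\tag{4.11}$$
where $\eta=C\mathcal X/r+CrkP+o(P)$ and $C$ depends only on the model. We drop the index $i$ in the proof.

*Model (P).* On $Q\cap\{v=u\}$ we have $u\le S$, and $e(v)=e(u)$ almost everywhere. Elsewhere $v=(z\pm g)_+$. There $e(v)\le\gamma^2$, unless $0<z\pm g\le H$, in which case $e(v)\le4$.

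For the plus sign, the exceptional points have $u>z+g$. They lie in $\{0<z+g\le k\}$, which has volume $kL^{d-1}$ in $Q$, or in $\Gamma^-\cap E_k$. For the minus sign, they have $u<z-g$ and lie in $\Gamma^+\setminus E_r$. The first claim follows from (4.2) and (4.9).

Since $v\ge z-g$ and $v\ge\min(u,z+g)$, the set in the second claim is contained in the union of the three sets in (4.9).

*Model (B).* We bound the errors in both claims on each simplex $\tau$ that meets $Q$. If $z+g<-r$ on $\tau$, then $v=0$ there and $\tau$ misses $U\cup W$, so there is no error.

Suppose $\tau$ meets $\{|z+g|\le r\}$. Then $v\le2r$ on $\tau$, so the error is at most $Cr^2$. Over all cells, $O(r\theta P)$ such simplices are not contained in $\{g=h\}$. Of the others, only $o(P)$ have $\max_\tau u>2k$. This follows from (4.9), since then $u>k$ on a fixed fraction of $\tau$. On the rest, $v\le u\le2k<H$ and $\tau$ misses $U$. These contribute at most $Crk^2P$.

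All other simplices have $z+g>r$ throughout. At their vertices, $v-z=\operatorname{med}(-g,u-z,g)$. The median is 1-Lipschitz for the maximum norm, and partial derivatives are difference quotients along edges. Hence
$$|\nabla v-n|^2\le|\nabla u-n|^2+d\gamma^2\quad\text{on }\tau.\tag{4.12}$$
There are four cases.

1. *$\max_\tau u>S$.* If $\min_\tau u>L$, then $v=I(z+g)>H$ and $e(v)\le d\gamma^2$. Otherwise Lemma 5, with $b=L$, shows that a bounded neighbourhood of $\tau$ has $\mu$-mass at least $cS$. There are at most $CP/S$ such simplices. Each contributes at most $CL^2$, for a total of $o(P)$.
2. *$H<u\le S$ on $\tau$.* Then $v>H$, and (4.12) gives $e(v)\le e(u)+d\gamma^2$.
3. *$\min_\tau u\le H$ and $r<\max_\tau u\le S$.* Then $e(u)\ge cr^2$, and (4.12) gives $\sqrt{e(v)}\le\sqrt{e(u)}+3$. Both errors are at most $(C/r)\int_{\tau\cap Q}e(u)$.
4. *$u\le r$ on $\tau$.* If $z-g<-r$ on $\tau$, then $v=u$ and $\tau$ misses $U$. If $z-g>r$ on $\tau$, then $v=I(z-g)>H$ and $e(v)\le d\gamma^2$. Otherwise $\tau\cap Q\subset\Gamma^+\setminus E_r$ and $v\le2r$, so the error is at most $Cr^2|\tau\cap Q|$.

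With (4.2) and (4.9), this proves (4.11).

**Step 5: conclusion.** Integrating $\partial_n(v_i-H)_+$ along fibres gives
$$\int_{Q_i}|\nabla v_i|^2-L^d=\int_{Q_i}e(v_i)-2HL^{d-1}-|Q_i\cap\{v_i>H\}|.$$
Sum over $i$, and use (4.11) and then (4.10):
$$\sum_iY_i\le\mathcal X-2HP-|E_H\cap W|+2\eta+o(P)\le|E_H\setminus W|-V+2\eta+o(P).$$
Choose $r$ large in terms of $\varepsilon,H,M$, and then $k$ small. For large $R$ we then have $\eta\le\varepsilon P/3$. ∎

### 4.3 Proof of the upper bound in Theorem 2

The finiteness of $\sigma$ is proved in §5, using only (3.5). By (2.3), $\sigma\le C_*$, so we may discard events of probability at most $e^{-V-C_*P}$.

Fix $\varepsilon\in(0,1)$ and let $F=F_{m,m}$. We choose the parameters in the following order.

* By (3.4), we may assume $|F|\le V+(M-1)P$, with $M$ independent of $m$.
* Choose $m$ so that at most $e^{\varepsilon P}$ such sets $F$ occur.
* Choose $H\ge4m$ so that $|E_H\setminus F|\le\varepsilon P$. Then $|E_H|\le V+MP$.
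* Take $r$ and $k$ from Proposition 7.
* By (3.4) and Proposition 6(a) for $F_{k/4,m_0}$, we may assume $|E_k|\le V+M'P$ for some constant $M'$.

Then, for some frame and some $F$,
$$F\setminus W\text{ is vacant}\qquad\text{and}\qquad\sum_iY_i\le|F\setminus W|-V+2\varepsilon P.$$
For a fixed frame and a fixed $F$, the first event and the variables $Y_i$ are independent. By Markov's inequality, (4.3) and (4.1), the probability is at most
$$e^{-|F\setminus W|}\,e^{|F\setminus W|-V+2\varepsilon P}\prod_i\Xi(Q_i)\le e^{-V-\sigma P+2\varepsilon P+o(P)}.$$
There are at most $e^{\varepsilon P+o(P)}$ choices, and $\varepsilon$ is arbitrary. ∎

## 5. The lower bound

In this section $\theta>0$ is a small fixed number and $L\ge\theta^{-3}$ is fixed and large. The constants $C$ depend on neither. After a translation, $\Lambda\supset B_{5R/4}$.

**Choice of cells.** Partition the unit sphere into finitely many Jordan measurable pieces $\Theta_a$ of diameter at most $1/L$. For each piece, choose a cell $Q^a$ whose normal is within $2/L$ of every point of $\Theta_a$ and which satisfies
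$$\log\Xi(Q^a)\ge L^{d-1}\sup_{\Theta_a}\kappa_L-1 .$$
By (2.3), values $\mathcal E(Q^a)>2L^d$ contribute at most half of $\Xi(Q^a)$. So there is an integer $b_a$ with
$$\mathbb P\big(\mathcal E(Q^a)\le b_a\big)\ge cL^{-d}\,\Xi(Q^a)\,e^{b_a-L^d}.\tag{5.1}$$

In the hyperplane orthogonal to $n_{Q^a}$, take a grid of spacing $(1+2\theta)L$ aligned with $Q^a$. Lift it along $n_{Q^a}$ to $-R\Theta_a$, and discard the points within distance $dL$ of the boundary of that piece. We can keep exactly $\lfloor(1-C\theta)|\Theta_a|(R/L)^{d-1}\rfloor$ points.

Centre a translate of $Q^a$ within distance $C$ of each point, using lattice translations in model (B). Call all these cells $Q_1,\dots,Q_N$, with height functions $z_i$ and thresholds $b_i$. The cubes $(1+\theta)Q_i$ are disjoint. The limit
$$\alpha=\lim_{R\to\infty}P^{-1}\sum_i\big(b_i-L^d/2\big)$$
exists.

**The background profile.** Let $\hat u$ be the analytic continuation of $u_R$ to $B_{(1+c)R}$. It is negative outside $\bar B_R$, and $|\nabla^l\hat u|\le CR^{1-l}$ for $l\le3$. Let $\chi_i$ be a standard smooth cutoff that equals $1$ on $(1+\theta/2)Q_i$ and is supported in $(1+\theta)Q_i$. Put
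$$\varphi=\sum_i\chi_i(z_i-\hat u),\qquad\psi=\hat u+\varphi,$$
and extend $\psi_+$ by zero. Then $|\nabla^l\varphi|\le C(\theta L)^{-l}$ for $0\le l\le3$.

A bounded shift of $Q_i$ makes $z_i-\hat u$ positive on the support of $\chi_i$, and another makes it negative. So each cell can be made to increase or to decrease $|\{\psi>0\}|$, by at most $(2L)^d$. Choosing the shifts one at a time, we arrange that
$$|\{\psi>0\}|=V+o(P).\tag{5.2}$$

Integration by parts, with the continuum Laplacian, gives
$$\mathcal D(\psi_+)-\mathcal D(u_R)=\int_{\psi>0}|\nabla\varphi|^2-2\int(\psi_+-u_R)\Delta\hat u-\int\big(1_{\{\psi>0\}}-1_{B_R}\big)|\nabla\hat u|^2 .$$
The first term is at most $CP/(\theta^2L)\le C\theta P$. The second is $o(P)$. The third is $o(P)$ by (5.2), since $|\nabla\hat u|=1+O(1/R)$ within bounded distance of $\partial B_R$. Thus
$$\mathcal D(\psi_+)\le\lambda_RT+C\theta P.$$

Choose $C_2$ so that the shell $\mathcal A=\{\,||x|-R|\le C_2\}$ contains the $3r_0$-neighbourhood of $\{\psi=0\}$. Every fibre of every cell crosses the shell, and $NL^{d-1}\ge(1-C\theta)P$. Hence
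$$\Big|\mathcal A\setminus\bigcup_iQ_i\Big|\le C\theta P.\tag{5.3}$$

In model (B), replacing $\psi_+$ by $I\psi_+$ changes the energy outside the cells by at most $C\theta P$. To see this, consider the lattice cubes.

* Those that meet $\{\psi=0\}$ are covered by (5.3).
* Those in $\{\psi>0\}$ that meet a cell give no error, because $\psi$ is affine on them.
* On any other cube in $\{\psi>0\}$, expand $\psi$ about the centre. The triangulation is centrally symmetric, so the terms linear in $\nabla^2\psi$ integrate to zero. The error is $O\big(\sup(|\nabla^2\psi|^2+|\nabla^3\psi|)\big)$. These errors sum to at most $CR^{d-2}+CP/(\theta^3L^2)$.

**The event.** Require that $B_{R+C_2}\setminus\bigcup_iQ_i$ be vacant, and that $\mathcal E(Q_i)\le b_i$ for every $i$. These conditions are independent. By (5.2) and (5.3), the set required to be vacant has volume at most $V-NL^d/2+C\theta P$. By (5.1), the event has probability at least
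$$\exp\big(-V+\alpha P+(1-C\theta)\bar\kappa_LP-C\theta P\big).\tag{5.4}$$

On this event, let $f$ equal a minimiser for $\mathcal E(Q_i)$ on each $Q_i$, and $I\psi_+$ elsewhere. The two definitions agree within distance $2r_0$ of $\partial Q_i$. So $f\in\mathcal V$, and $f$ vanishes on all traps. Moreover
$$\mathcal D(f)\le\lambda_RT+(\alpha+C\theta)P,\qquad\int^*f^2\ge T-O(R^d).$$
Since $P/T=2\lambda_R/R$ by (2.2), it follows that $\lambda(\Lambda)\le\lambda_{R'}$, where $R'=R-\alpha-C\theta$.

The number $\alpha$ does not depend on $R$, so $R'$ takes every large value. Also $V_{R'}=V-(\alpha+C\theta+o(1))P$. So (5.4) gives
$$\liminf_{R\to\infty}\frac{\log\mathbb P(\lambda(\Lambda)\le\lambda_R)+V_R}{P_R}\ge(1-C\theta)\bar\kappa_L-C\theta.$$

By (3.5), $\bar\kappa_L$ is bounded above. With (2.3), this shows that $\sigma$ is finite. Now take the limit superior as $L\to\infty$, and then let $\theta\to0$. This completes the proof of Theorem 2. ∎

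## 6. Consequences

### Proof of Corollary 3

Write $\varrho(\Lambda)=j/\sqrt{\lambda(\Lambda)}$.

**(1)** Let $t=T_R$ and $\Lambda=(-t,t)^d$. We first show that
$$\log\mathbb Ee^{-t\lambda(\Lambda)}=-V-t\lambda_R-\sigma P+o(P).\tag{6.1}$$
The lower bound comes from the event $\{\lambda(\Lambda)\le\lambda_R\}$.

For the upper bound, the ranges $\varrho<R/C$ and $\varrho>CR$ are negligible when $C$ is large. Cut the remaining range into intervals of length $1/R$. By Theorem 2, the interval starting at $\rho$ contributes at most $\exp(-V_\rho-t\lambda_\rho-\sigma P_\rho+o(P))$. We have
$$V_\rho+t\lambda_\rho\ge V+t\lambda_R+cR^{d-2}(\rho-R)^2,\qquad|P_\rho-P|\le CR^{d-2}|\rho-R|,$$
and (6.1) follows.

Now average over the starting point, using stationarity. The spectral theorem and the exit-time estimate give the upper bound below. Testing the killed semigroup against the ground state, with (3.1), gives the lower bound:
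$$ct^{-d}e^{-t\lambda_R}\,\mathbb P\big(\lambda(\Lambda)\le\lambda_R\big)\le Z(t)\le Ct^d\,\mathbb Ee^{-t\lambda(\Lambda)}+Ce^{-ct}.$$
Since $t\lambda_R=dV/2$, this proves (1).

For $n$ discrete steps, put $t=n\delta^2/(2d)$. By Perron–Frobenius, the same bounds hold with $e^{-t\lambda}$ replaced by $(1-\delta^2\lambda/(2d))^n$. This quantity is at most $e^{-t\lambda}$. At $\lambda=\lambda_R$ it equals $e^{-t\lambda_R-O(R^{d-2})}$. So the expansion is unchanged.

**(2)** Dirichlet bracketing gives $\mathcal N(\lambda_R)\ge c|\Lambda|^{-1}\mathbb P(\lambda(\Lambda)\le\lambda_R)$. The Laplace transform of $\mathcal N$ at $t+1$ is the averaged diagonal of the killed heat kernel, which is at most $CZ(t)$. So $\mathcal N(\lambda_R)\le Ce^{(t+1)\lambda_R}Z(t)$. Take $t=T_R$.

**(3)** Fix $\varepsilon>0$. For a cube $\Lambda'$ of side $R^2$, Theorem 2 gives
$$\mathbb P\big(\varrho(\Lambda')\ge R-\sigma\pm\varepsilon\big)=\ell^{-d}e^{(\mp\varepsilon+o(1))P}.$$
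The cube $\Lambda=(-\ell,\ell)^d$ contains $c\ell^dR^{-2d}$ such cubes with independent eigenvalues. So $\varrho(\Lambda)\ge R-\sigma-\varepsilon$, except with probability at most $e^{-\varepsilon P/2}$.

Conversely, cover $\Lambda$ by at most $\ell^d$ overlapping cubes $\Lambda'$. The IMS localisation formula gives $\lambda(\Lambda)\ge\min\lambda(\Lambda')-CR^{-4}$. So $\varrho(\Lambda)\le R-\sigma+2\varepsilon$, except with probability at most $e^{-\varepsilon P/2}$.

These probabilities are summable along $\ell=2^i$, and doubling $\ell$ changes $R$ by $o(1)$. The Borel–Cantelli lemma and monotonicity give $\varrho(\Lambda)=R-\sigma+o(1)$ almost surely. ∎

### Proof of Proposition 4

**Model (B).** Let $f_y=I[u_R(\cdot-y)]$ and $V_y=\int^*1_{B_R(y)}$. Average over $y\in[0,\delta)^d$. The averages of $V_y$ and $\int^*f_y^2$ are $V$ and $T$. The average of $\mathcal D(f_y)$ is
$$\mathcal D(u_R)-\sum_{l=1}^d\int\operatorname{Var}_{[x,x+\delta e_l]}(\partial_lu_R)\,dx,$$
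where the variance is taken under the uniform measure on the segment.

Suppose a segment crosses $\partial B_R$ at a point with normal $n$, with a fraction $s$ of its length inside. Its variance is $n_l^2s(1-s)+o(1)$. So the subtracted sum is at least
$$\frac\delta6\int_{\partial B_R}\sum_l|n_l|^3-o(P)\ge(c_0-o(1))P,\qquad c_0=\frac{\delta}{6\sqrt d}.$$
Hence some $y$ satisfies
$$\mathcal D(f_y)-\lambda_R\int^*f_y^2+V_y\le V-c_0P+o(P).$$

Also $V_y=V+O(P)$ and $\int^*f_y^2=T(1+O(1/R))$. With probability $e^{-V_y}$, no site of $B_R(y)$ is a trap. In that case
$$T\lambda(\Lambda)\le T\lambda_R+V-V_y-c_0P+o(P).$$
Comparison with (6.1) gives $\sigma\le-c_0$.

**Model (P), monotonicity.** Let $a'<a$ and $b=a-a'$. If an open set $O$ avoids the traps of radius $a$, then $O+B_b$ avoids those of radius $a'$. By [BL], $\varrho_a(\Lambda)\ge R$ implies $\varrho_{a'}(2\Lambda)\ge R+b$. Theorem 2 then gives $\sigma(a)\ge\sigma(a')+b$.

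**Model (P), small traps.** Fix $l\ge1$. With probability at least $\frac12e^{-V_{R-l}}$, the ball $B_{R-l}$ is vacant and $B_{R+1}$ contains at most $ClP$ points.

Points have zero capacity when $d\ge2$. So there are cutoffs $\chi_a$, supported in $B_1$ and equal to $1$ on $\bar B_a$, with $\mathcal D(\chi_a)\to0$ as $a\to0$. On the event above, the function
$$f=\Big(u_R-Cl\max_{x\in\omega\cap B_{R+1}}\chi_a(\cdot-x)\Big)_+$$
vanishes on all traps and satisfies $\int f^2\ge T-O(P)$. For small $a$,
$$\mathcal D(f)\le\lambda_RT+Cl^3P\,\mathcal D(\chi_a)^{1/2}\le\lambda_RT+P/2.$$
Thus $\lambda(\Lambda)\le\lambda_{R-1}$, and Theorem 2 gives $\sigma(a)\le1-l$. Since $l$ is arbitrary, $\sigma(a)\to-\infty$ as $a\to0$. ∎
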